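\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
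\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Birational Torelli theorems]
{Tyurin parameters and moduli of bundles.\\
Unramified classes\\ and birational Torelli theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lax operator algebras are built from Tyurin parameters, which are birational
coordinates for framed vector bundles on a compact Riemann surface. The
classical Torelli theorems recover the surface from the isomorphism class of a
moduli space of bundles. In this article it is recovered from stable birational
data. We first consider bundles of rank $r\ge2$ with trivial determinant. The
covariant matrix functions of their Tyurin parameters form a division algebra.
For every curve of genus $g\ge2$, $(r,g)\ne(2,2)$, its stable isomorphism class
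determines the Jacobian up to isogeny, and it is never the class of generic
matrices. Next we give, for every genus, a semisimple group for which the
function field of a moduli space of principal bundles suffices. For a very
general curve of genus at least four this unirational variety is stably
birational to the corresponding moduli space of no other curve of that genus.
Both results come from unramified classes of degree three on the product of the
moduli space with a curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

A general framed vector bundle of rank $r$ and degree $rg$ on a compact Riemann
surface $\Sigma$ of genus $g$ is described by its \emph{Tyurin parameters}
\cite{Ty}. These are $rg$ points $\gamma_s\in\Sigma$ together with lines
$\alpha_s\in\PP^{r-1}$. Krichever \cite{Kr} took them as coordinates for Lax
equations on curves, and they are the defining data of the Lax operator algebras
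of Krichever and Sheinman \cite{KSh}. The multi-point theory of these algebras
is due to Schlichenmaier \cite{Sch}. For other structure groups see \cite{Wo},
\cite{She}. Tyurin parameters are coordinates only in the birational sense. This
raises the question how much of $\Sigma$ is retained by the birational geometry
of the moduli spaces.

The isomorphism class of a moduli space retains everything. This is the Torelli
theorem of Mumford and Newstead, Tyurin, and Narasimhan and Ramanan \cite{MN},
\cite{Ty2}, \cite{NR1}. It has been extended to arbitrary degree \cite{KP}, to
principal bundles \cite{BH2}, and to twisted bundles \cite{GGL}.

The birational results point the other way. King and Schofield \cite{KS} showed
that for fixed determinant and coprime rank and degree the moduli space is
rational, so that nothing of $\Sigma$ is left. In general they reduce to degree
zero, by maps which respect the Brauer class obstructing a universal bundle. For
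representations of quivers the same method goes further and ends with generic
matrices \cite{Sf}, which have no moduli. Certain spaces of symplectic bundles
are rational \cite{BH1}. For $\SL_r$ and $\PGL_r$ the unramified Brauer group
vanishes \cite{BHH1}, \cite{BHH2}.

\smallskip

We show that the curve can nevertheless survive, even if indeterminates are
adjoined. Let $M$ be the moduli space of stable bundles of rank $r\ge2$ with
trivial determinant. Birationally it is the quotient of a space of Tyurin data
by $\PGL_r$. The rational maps from these data to $r\times r$ matrices which are
covariant under conjugation form a division algebra $D_r(\Sigma)$ with centre
$\C(M)$. An example of such a map is the value at a fixed point of a Lax
operator which depends covariantly on the data.

Our first result is Theorem~\ref{T:vector}. It holds for all curves of genus at
least two, apart from rank two in genus two. \emph{If $D_r(\Sigma)$ and
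$D_r(\Sigma')$ become isomorphic after adjoining central indeterminates, then
the Jacobians of $\Sigma$ and $\Sigma'$ are isogenous.} Moreover, $D_r(\Sigma)$
is never stably isomorphic to the division algebra of generic matrices. Thus the
reduction of King and Schofield cannot be continued as it can for quivers.

\smallskip

Our second aim is to do without the algebra. For $g\ge2$ we take
\[
G=(\SL_2)^V/\mu,\qquad V=\F_2^{2g+3},
\]
where the central subgroup $\mu$ consists of the affine functions on $V$. Let
$Y(\Sigma)$ be the component of the moduli space of semistable $G$-bundles on
which all adjoint factors have odd degree. It is a unirational variety. The main
result is Theorem~\ref{T:main}. \emph{Let $\Sigma$ be very general and $\Sigma'$
any curve of the same genus. If $Y(\Sigma)$ and $Y(\Sigma')$ are stably
birational, then the Jacobians are isogenous, and for $g\ge4$ the curves are
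isomorphic.}

Here \emph{very general} means outside a countable union of proper closed
subvarieties of $\mathcal M_g$. The group $G$ depends on $g$ and is not simple.
We do not decide whether the variety $M$ itself is stably rational.

\smallskip

Both theorems use one invariant, introduced in Section~\ref{S:inv}. It attaches
a group $\T(C;K,\beta)$ to a function field $K$, a class $\beta\in\Br(K)$ and an
auxiliary curve $C$. We bound this group from above by means of homomorphisms
from the Jacobian of $C$ to that of $\Sigma$. To bound it from below we
construct two explicit classes in Section~\ref{S:classes}. The results are
collected in Section~\ref{S:results}. The bounds are proved in
Sections~\ref{S:vector} and~\ref{S:principal}.

Several ideas are taken from earlier work. The link between unramified
cohomology of degree three and families of codimension two cycles is due to
Colliot-Th\'el\`ene and Voisin \cite{CTV}, \cite{Vo}. Products with a curve
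appear in \cite{CT}, where a method of Gabber is used to show non-vanishing. Our
first class is the Rost invariant of $\SL_1(D)$ \cite{GMS}. A related class on
quadric surface bundles over a line was studied in \cite{CTP}. Our second class
is built from Merkurjev's invariant of quaternion algebras subject to a linear
relation \cite{Me}. On the classifying space of $G$ no non-zero invariant of
degree three is unramified, see \cite{Ba}. The new point is that on the moduli
space the genus limits the possible ramification. For the variation of stable
birational types in families of hypersurfaces see Shinder \cite{Shi}.

\section{The moduli spaces}\label{S:moduli}

Unless stated otherwise, curves are smooth, projective, connected and defined
over $\C$. We write $J(C)$ for the Jacobian of $C$. The curve $\Sigma$ has genus
$g\ge2$ and a base point $P_0$.

\subsection{Vector bundles}\label{S:vb}

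Let $r\ge2$, let $M$ be the moduli space of stable bundles of rank $r$ with
trivial determinant, and put $K=\C(M)$. A universal bundle $E$ exists only
\'etale locally on $M$. But $\End(E_{P_0})$ descends to an Azumaya algebra on
$M$. We denote its generic fibre by $D=D_r(\Sigma)$ and its Brauer class by
$\beta$. The class has order $r$, see \cite{BBGN} or Section~\ref{S:lower}, so
$D$ is a division algebra. The appendix gives the translation into Tyurin
parameters.

The sheaf $\E=\mathcal{H}om(E_{P_0},E)$ descends as well. On $\Sigma_K$ it is a
locally free right $D\otimes\OO$-module of rank one. The line bundle
$\det E\otimes\det E_{P_0}^{-1}$ is canonically trivial. Hence taking
determinants gives a map
\begin{equation}\label{E:det}
\det:\E\to\OO,\qquad \det(su)=\det(s)\Nrd(u),
\end{equation}
which sends local generators to units.

Two central simple algebras $D/K$ and $D'/K'$ are called \emph{stably
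isomorphic} if $D\otimes_KK(t_1,\dots,t_n)$ and
$D'\otimes_{K'}K'(t_1,\dots,t_{n'})$ are isomorphic as $\C$-algebras for some
$n,n'$.

\subsection{Principal bundles}\label{S:pb}

Let $N$ be the moduli space of stable bundles of rank two with determinant
$\OO(P_0)$. It is smooth, projective and rational, it carries a universal
bundle, and $\Pic N=\Z$. Its intermediate Jacobian is $J(\Sigma)$ \cite{MN}. The
group $J_2=J(\Sigma)[2]$ acts on $N$ by tensor product, and $N/J_2$ is the
moduli space of stable $\PGL_2$-bundles of odd degree. The fixed locus of
$\xi\ne0$ is isomorphic to the Prym variety of the double cover defined by
$\xi$. In particular it is connected of dimension $g-1$ \cite{NR2}.

Put $m=2g+3$ and $V=\F_2^m$. We will use polynomial functions from $V$ to
$\F_2$-vector spaces, and the following elementary fact.
\begin{equation}\label{E:sum}
\begin{gathered}
\text{A function of degree $\le d$ has sum zero}\\
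\text{over every affine subspace of dimension $>d$.}
\end{gathered}
\end{equation}
Identify the centre of $(\SL_2)^V$ with the space of functions $V\to\F_2$. Let
$\mu$ be the subgroup of affine functions, and $G=(\SL_2)^V/\mu$.

A $G$-bundle on a scheme $S$ gives $\PGL_2$-bundles $P_v$, $v\in V$. Let
$w_2(P_v)\in\HH^2(S,\Z/2)$ be the obstruction to lifting $P_v$ to $\SL_2$. A
family $(P_v)$ comes from a $G$-bundle if and only if $v\mapsto w_2(P_v)$ is
affine. Indeed, the obstruction to this is the image of $(w_2(P_v))_v$ in
$\HH^2(S,\F_2^V/\mu)$.

We call a $G$-bundle on $\Sigma$ \emph{odd} if all $P_v$ have odd degree. This
is one topological type, so the stack of odd $G$-bundles is smooth and
irreducible \cite{Ho}. By \cite{BLS} the moduli space of semistable odd
$G$-bundles is
\begin{equation}\label{E:Y}
Y(\Sigma)=N^V/\A,\qquad \A=\HH^1(\Sigma,\mu)=\{\text{affine maps }V\to J_2\}.
\end{equation}
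The $v$-th projection $Y(\Sigma)\to N/J_2$ sends a bundle to $P_v$.

\section{The invariant}\label{S:inv}

\subsection{Conventions}\label{S:conv}

All fields contain $\Qb$. We fix compatible roots of unity and write
$\HH^i(L)=\HH^i(L,\Q/\Z)$, so that $\HH^2(L)=\Br(L)$. By the Merkurjev--Suslin
theorem $\HH^i(L,\Z/n)$ is a subgroup of $\HH^i(L)$ for $i\le3$. The class of
$u\in L^*$ is denoted by $(u)$. For residues and specializations see \cite{GMS}.

Let $C$ be a curve with base point $c_0$, and let $e_j$ run through a basis of
$\HH^1(C,\Z)$. For $L\supset\C$ a class in $\HH^i(L(C))$ is called
\emph{constant} if it comes from $\HH^i(L)$. A \emph{valuation} of $L$ will be a
discrete valuation $\nu$ which is trivial on $\C$. If $\kappa$ is its residue
field, it has a Gauss extension to $L(C)$ with residue field $\kappa(C)$. Both
residue maps are denoted by $\partial_\nu$.

Let $\OO$ be a regular local $\C$-algebra with fraction field $L$ and residue
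field $F$. A regular system of parameters defines compatible specialization maps
\begin{equation}\label{E:sp}
\spe:\HH^i(L)\to\HH^i(F),\qquad \spe:\HH^i(L(C))\to\HH^i(F(C)).
\end{equation}
They commute with multiplication by the $e_j$. On classes which are defined over
the local ring at the generic point of $C_F$ they are given by restriction.

\subsection{The statements}

\begin{lemma}\label{L:normal}
Assume that $\theta\in\HH^3(L(C))$ has no residues at the closed points of
$C_L$. Let $\theta(c_0)\in\HH^3(L)$ be its value at $c_0$. Then
\begin{equation}\label{E:normal}
\theta-\theta(c_0)=\sum_je_j\cup b_j\qquad\text{with } b_j\in\Br(L).
\end{equation}
If $\nu$ is a valuation of $L$ and $\partial_\nu\theta$ is constant, then
$\partial_\nu(\theta-\theta(c_0))=0$.
\end{lemma}

We denote by $\RR(C,L)\subset\HH^3(L(C))$ the group of all classes
$\sum e_j\cup b_j$. By the lemma these are the classes which have no residues on
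$C_L$ and vanish at $c_0$.

\begin{definition}\label{D:T}
Let $K$ be a function field over $\C$ and $\beta\in\Br(K)$. A class
$\theta\in\RR(C,K)$ is called \emph{$\beta$-unramified} if
\[
\partial_\nu\beta_L=0\quad\Longrightarrow\quad\partial_\nu\theta_L=0
\]
for every field $L\supset K$ and every valuation $\nu$ of $L$. The group of
these classes, modulo the subgroup $\HH^1(C,\Z)\cup\beta$, is denoted by
$\T(C;K,\beta)$.
\end{definition}

\begin{proposition}\label{P:stable}
Restriction is an isomorphism $\T(C;K,\beta)\cong\T(C;K(t),\beta)$.
\end{proposition}

For a smooth connected variety $U$ we put
\[
\Lambda(C,U)=\operatorname{coker}\bigl(\CH^2(U)\to\CH^2(U_{\C(C)})\bigr).
\]

\begin{proposition}\label{P:upper}
Let $K=\C(U)$ and $\beta\in\Br(U)$. There is a homomorphism
\[
\delta:\T(C;K,\beta)\to\Lambda(C,U)\otimes\Q/\Z
\]
such that every element of its kernel is represented by a class
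$\sum e_j\cup b_j$ with $b_j\in\Br(U)$.
\end{proposition}

\begin{lemma}\label{L:rank}
Let $W$ be a smooth projective rational variety with intermediate Jacobian
$J^3(W)$. Let $W^\circ\subset W$ be open and $\pi:W^\circ\to U$ projective and
surjective. Then
\[
\dim_\Q\Lambda(C,U)\otimes\Q\ \le\ \rk\Hom(J(C),J^3(W)).
\]
\end{lemma}

\subsection{The proofs}

\begin{proof}[Proof of Lemma~\ref{L:normal}]
By the localization sequence $\theta$ comes from $\HH^3(C_L,\Q/\Z)$. The
K\"unneth formula decomposes this group as
\[
\HH^3(L)\ \oplus\ \HH^1(C,\Z)\otimes\HH^2(L)\ \oplus\ [c_0]\otimes\HH^1(L).
\]
The second summand vanishes at $c_0$, and the third at the generic point. This
gives \eqref{E:normal}. The residue of \eqref{E:normal} is
$\pm\sum e_j\cup\partial_\nu b_j$, which has value zero at $c_0$. If it is
constant, it is therefore zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:stable}]
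Restriction is injective and preserves $\beta$-unramified classes. Let
$\theta\in\RR(C,K(t))$ be $\beta$-unramified, and consider a closed point of the
affine line over $K(C)$. If the corresponding valuation is trivial on $K(t)$, it
is a closed point of $C_{K(t)}$. Otherwise it is the Gauss extension of a
valuation of $K(t)$ which is trivial on $K$, and $\beta$ is unramified there. In
both cases $\theta$ has no residue. Hence $\theta$ comes from a class
$\theta_0\in\HH^3(K(C))$.

The cohomology of a field injects into that of a purely transcendental
extension. Thus $\theta_0$ has no residues on $C_K$ and vanishes at $c_0$. For
the same reason it is $\beta$-unramified, as one sees by extending a valuation
of $L$ to $L(t)$ in the Gauss manner.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:upper}]
Put $X=C\times U$. Bloch--Ogus theory \cite{BO} gives an exact sequence
\begin{equation}\label{E:BO}
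\HH^3(X,\Q/\Z)\to\HH^0(X,\mathcal H^3)\xrightarrow{\ d\ }
\CH^2(X)\otimes\Q/\Z\to\HH^4(X,\Q/\Z).
\end{equation}
It is functorial for morphisms of smooth varieties. Its second term consists of
the classes in $\HH^3(\C(X))$ without residues along divisors of $X$. A prime
divisor of $X$ either dominates $U$ or is the product of $C$ with a divisor of
$U$. So every $\beta$-unramified class $\theta$ lies in this term. Let
$\delta\theta$ be the image of $d\theta$ in $\Lambda(C,U)\otimes\Q/\Z$. It is
zero for $\theta=e\cup\beta$, since this class comes from the first term.

Assume $\delta\theta=0$. By localization for Chow groups,
\[
d\theta=C\times z+\sum_{c\in C}[c]\times z_c,\qquad
z\in\CH^2(U)\otimes\Q/\Z,\quad z_c\in\Pic(U)\otimes\Q/\Z.
\]
Restriction to $\{c_0\}\times U$ shows $z=0$. As $J(C)$ is divisible, the
remaining sum equals $[c_0]\times z'$ with $z'=\sum z_c$. Its cohomology class
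vanishes by \eqref{E:BO}. The map $\Pic(U)\otimes\Q/\Z\to\HH^2(U,\Q/\Z)$ is
injective, so $z'=0$. Hence $\theta$ comes from $\HH^3(X,\Q/\Z)$. The K\"unneth
formula and $\theta(c_0)=0$ now give the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:rank}]
Let $h$ be a relatively ample class and $n$ the relative dimension of $\pi$. Up
to a non-zero factor, $\pi_*(h^n\cdot\ )$ is a left inverse of $\pi^*$, both over
$\C$ and over $\C(C)$. So $\Lambda(C,U)\otimes\Q$ embeds into
$\Lambda(C,W^\circ)\otimes\Q$, which is a quotient of $\Lambda(C,W)\otimes\Q$.

A cycle $Z\in\CH^2(C\times W)$ induces a homomorphism $J(C)\to J^3(W)$, which
depends only on the class of $Z$ in $\Lambda(C,W)$. Suppose that it is zero.
Since $\CH_0(W)=\Z$, the Abel--Jacobi map is injective on homologically trivial
cycles of codimension two \cite{BS}. Thus $Z_c=Z_{c_0}$ in $\CH^2(W)$ for all
$c$. Then a multiple of $Z-C\times Z_{c_0}$ vanishes over the generic point of
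$C$, see \cite{BS} or \cite[Thm.~10.19]{VoB}. So $Z$ is torsion in
$\Lambda(C,W)$.
\end{proof}

\section{Geometric classes}\label{S:classes}

\subsection{The Tyurin class}

We use the notation of Section~\ref{S:vb}. Choose a generator $s$ of the generic
fibre of $\E$ and put
\begin{equation}\label{E:tau}
\tau=\beta\cup(\det s)\in\HH^3(K(\Sigma),\Z/r).
\end{equation}
The cup product of $\beta$ with a reduced norm is zero \cite{GMS}. By
\eqref{E:det} the class $\tau$ does not depend on $s$.

\begin{proposition}\label{P:tau}
The class $\tau$ lies in $\RR(\Sigma,K)$ and is $\beta$-unramified.
\end{proposition}

\begin{proof}
At any given closed point of $\Sigma_K$ we may take for $s$ a local generator.
Then $\det s$ is a unit, and $\tau$ has no residue. At $P_0$ we may take
$s(P_0)=\mathrm{id}$, so $\tau(P_0)=0$. Let $\nu$ be a valuation of $L\supset K$
with $\partial_\nu\beta=0$. Then $\beta$ specializes to a class
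$\bar\beta\in\Br(\kappa)$, and $\partial_\nu\tau=\pm\nu(\det s)\bar\beta$. This
is constant,, hence zero by Lemma~\ref{L:normal}.
\end{proof}

We can move $\tau$ to other curves. A homomorphism $\varphi:J(\Sigma)\to J(C)$
may be viewed as a map $\HH^1(\Sigma,\Z)\to\HH^1(C,\Z)$. It is induced by an
integral combination of curves in $\Sigma\times C$ which are finite over both
factors. Restriction and corestriction along these curves define maps
\begin{equation}\label{E:phi}
\varphi_*:\HH^i(L(\Sigma))\to\HH^i(L(C)),\qquad
\varphi_*(e\cup b)=\varphi(e)\cup b
\end{equation}
for every field $L\supset\C$. The formula shows that on $\RR(\Sigma,L)$ the map
$\varphi_*$ depends only on $\varphi$, additively, and commutes with residues
and specializations. Hence we obtain a homomorphism
\begin{equation}\label{E:map}
\Hom(J(\Sigma),J(C))\otimes\Z/r\to\T(C;K,\beta),\qquad
\varphi\mapsto\varphi_*\tau .
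\end{equation}

\subsection{Quaternion algebras on $Y(\Sigma)$}

The generic $\PGL_2$-bundle of odd degree has no automorphisms. It is therefore
defined over $K_0=\C(N)^{J_2}$, and gives a quaternion algebra $Q$ over
$K_0(\Sigma)$.

Choose a basis $\xi_j=\OO(\Delta_j)$, $j=1,\dots,2g$, of $J_2$ and functions
$f_j$ on $\Sigma$ with divisor $2\Delta_j$. The $f_j$ are independent modulo
squares, also over every algebraically closed extension of $\C$. Choose
$\rho_j\in\C(N)^*$ with $\xi_i(\rho_j)=(-1)^{\delta_{ij}}\rho_j$, and put
$a_j=\rho_j^2\in K_0$.

\begin{lemma}\label{L:Q}
There are $\epsilon_{ij}\in\{0,1\}$ such that, in $\Br(K_0(\Sigma))$,
\begin{equation}\label{E:Q}
[Q]=\sum_j(a_j,f_j)+\sum_{i<j}\epsilon_{ij}\,(a_i,a_j).
\end{equation}
\end{lemma}

\begin{proof}
Let $E$ be a universal bundle on $\Sigma\times N$. Then $\xi_j^*E$ is isomorphic
to $E(\Delta_j)$ up to a line bundle from $N$. The group $J_2$ acts trivially on
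$\Pic N=\Z$. Comparing determinants, we see that this line bundle is trivial.

Hence there is a $\xi_j$-semilinear automorphism $\phi_j$ of the generic fibre
$\mathbb E$ of $E$ which carries $E$ onto $E(\Delta_j)$. The automorphisms of
$E$ are the constants. After rescaling we thus have $\phi_j^2=f_j^{-1}$, and the
commutators of the $\phi_j$ are constants. As $\phi_i$ commutes with $\phi_j^2$,
we get $\phi_i\phi_j=(-1)^{\epsilon_{ij}}\phi_j\phi_i$.

The algebra $Q$ consists of the endomorphisms of $\mathbb E$ over $K_0(\Sigma)$
which commute with all $\rho_j$ and $\phi_j$. Put
$\phi_j'=\phi_j\prod_{i<j}\rho_i^{\epsilon_{ij}}$. The pairs $(\rho_j,\phi_j')$
generate mutually commuting quaternion algebras
$(a_j,\ f_j^{-1}\prod_{i<j}a_i^{\epsilon_{ij}})$. The double centralizer theorem
gives \eqref{E:Q}.
\end{proof}

Now let $K=\C(Y(\Sigma))$. Denote by $Q_v$, $a_{v,j}$, $\rho_{v,j}$ the
pull-backs of $Q$, $a_j$, $\rho_j$ along the $v$-th projection. If
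$v_1+v_2+v_3+v_4=0$, then $\prod_i\rho_{v_i,j}$ is invariant under $\A$. Hence
\begin{equation}\label{E:degrees}
v\mapsto(a_{v,j})\ \text{ is affine},\qquad
v\mapsto[Q_v]\ \text{ has degree}\le2.
\end{equation}

\subsection{The Arason class}

We use the Witt ring and its fundamental ideal $I$, see \cite{Lam}. As $-1$ is a
square, $2=0$ in the Witt ring. We write $\pf a=\langle1,a\rangle$ and
$\pf{a_1,\dots,a_n}=\pf{a_1}\cdots\pf{a_n}$. The norm form of $(a,b)$ is
$\pf{a,b}$, and
\begin{equation}\label{E:witt}
\langle b\rangle\pf a=\pf a+\pf{a,b}.
\end{equation}
The Clifford invariant $e_2$ on $I^2$ has kernel $I^3$ by Merkurjev's theorem.
The Arason invariant $e_3$ on $I^3$ is additive and vanishes on $I^4$. It
commutes with specialization, and $\partial e_3=e_2\partial$, where $\partial$
on forms is the second residue \cite{Ar}.

Let $n_v$ be the norm form of $Q_v$. By \eqref{E:degrees} and \eqref{E:sum} the
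sum of the $[Q_v]$ is zero. So we can define
\begin{equation}\label{E:omega}
\sigma=\sum_{v\in V}n_v\in I^3,\qquad \omega=e_3(\sigma)\in\HH^3(K(\Sigma)).
\end{equation}

\begin{proposition}\label{P:omega}
The class $\omega$ has no residues on $\Sigma_K$, and $\partial_\nu\omega=0$ for
every valuation $\nu$ of every field $L\supset K$. In particular,
$\omega-\omega(P_0)\in\T(\Sigma;K,0)$.
\end{proposition}

\begin{proof}
A quaternion algebra over a complete discretely valued field with uniformizer
$t$ has the form $(u,u')$ or $(c,tu)$. Here $u,u',c$ are units and $c$ is not a
square. In the first case the algebra is unramified and its norm form has second
residue zero. In the second case the algebra has residue $c$, and by
\eqref{E:witt} its norm form has second residue $\pf c+\pf{c,u}$.

The $f_j$ have even order everywhere. By \eqref{E:Q} all $Q_v$ are unramified on
$\Sigma_K$, and so is $\omega$.

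Now let $t\in L$ be a uniformizer for $\nu$. Over the completion of $L(\Sigma)$
write
\[
[Q_v]=q_v+(t)\cup c_v,\qquad q_v\in\HH^2(\kappa(\Sigma),\Z/2),\quad
c_v\in\HH^1(\kappa(\Sigma),\Z/2).
\]
This decomposition is additive. So $q_v$ and $c_v$ have degree $\le2$ in $v$.
Consider the affine map
\[
\xi:V\to\F_2^{2g},\qquad \xi_j(v)=\nu(a_{v,j})\bmod2,
\]
and its zero set $Z$. If $v\in Z$, then $c_v=0$ by \eqref{E:Q}. In general $c_v$
is the sum of $\sum_j\xi_j(v)(f_j)$ and a constant class. So $c_v\ne0$ for
$v\notin Z$. The set $Z$ is empty or an affine subspace of dimension at least
$m-2g=3$. This is the place where the genus enters.

For $v\notin Z$ write $Q_v=(c_v,tu_v)$, so that $q_v=(c_v,u_v)$. Then
\begin{equation}\label{E:res}
\partial_\nu\sigma=\sum_{v\in V}\pf{c_v}+\sum_{v\notin Z}\pf{c_v,u_v}.
\end{equation}
The Clifford invariant of the second sum is $\sum_Vq_v-\sum_Zq_v$. It vanishes
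by \eqref{E:sum}.

The first sum equals $\sum_V\langle c_v\rangle$. Write
$c_v=\sum_lp_l(v)\,(d_l)$ with polynomials $p_l$ of degree $\le2$ and
$d_l\in\kappa(\Sigma)^*$. Then
\[
\langle c_v\rangle=\prod_l\bigl(1+p_l(v)\pf{d_l}\bigr).
\]
Modulo $I^3$ this has degree $\le4<m$ in $v$. By \eqref{E:sum} the first sum
lies in $I^3$. Hence $\partial_\nu\omega=e_2(\partial_\nu\sigma)=0$. The last
assertion follows from Lemma~\ref{L:normal}.
\end{proof}

\section{Torelli theorems}\label{S:results}

The next two propositions evaluate the invariant. Their proofs are given in
Sections~\ref{S:vector} and~\ref{S:principal} respectively.

\begin{proposition}\label{P:vector}
Let $g,r\ge2$ and $(r,g)\ne(2,2)$. Let $K$ and $\beta$ be the centre and the
class of $D_r(\Sigma)$, and let $p$ be a prime dividing $r$. Then for every
curve $C$
\[
\dim_{\F_p}\T(C;K,\beta)[p]=\rk\Hom(J(C),J(\Sigma)).
\]
\end{proposition}

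\begin{proposition}\label{P:principal}
Let $g\ge2$ and $K=\C(Y(\Sigma))$.

\noindent(a) Suppose that there are no non-zero homomorphisms from $J(C)$ to
$J(\Sigma)$ or to the Prym variety of a connected \'etale double cover of
$\Sigma$. Then $\T(C;K,0)=0$.

\noindent(b) If $\Sigma$ is very general, then $\T(\Sigma;K,0)\ne0$.
\end{proposition}

We will also use the theorem of Bardelli and Pirola \cite{BP}: the Jacobian of a
very general curve of genus $g\ge4$ is not isogenous to the Jacobian of any
other curve.

\begin{theorem}\label{T:vector}
Let $r\ge2$, and let $\Sigma$, $\Sigma'$ be curves of genus at least two, at
least three if $r=2$.

\noindent(a) If $D_r(\Sigma)$ and $D_r(\Sigma')$ are stably isomorphic, then
$J(\Sigma)$ and $J(\Sigma')$ are isogenous. If moreover $\Sigma$ is very general
of genus at least four, then $\Sigma'\cong\Sigma$.

\noindent(b) The algebra $D_r(\Sigma)$ is not stably isomorphic to the division
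algebra of generic $r\times r$ matrices.
\end{theorem}

\begin{proof}
(a) Up to isogeny write $J(\Sigma)=\prod B_i^{m_i}$ and
$J(\Sigma')=\prod B_i^{n_i}$, with pairwise non-isogenous simple $B_i$. Put
$d_i=\rk\End B_i$. Apply Propositions~\ref{P:stable} and~\ref{P:vector} to
$C=\Sigma$ and to $C=\Sigma'$. We get
\[
\sum d_im_i^2=\sum d_im_in_i=\sum d_in_i^2 .
\]
Hence $\sum d_i(m_i-n_i)^2=0$. The second assertion follows from \cite{BP}.

(b) The stable class of the algebra of generic matrices does not depend on their
number, provided there are at least two. We take three. Let $\widetilde U$ be
the set of irreducible triples of matrices. Its complement has codimension at
least two. The quotient map $\widetilde U\to U$ is a $\PGL_r$-torsor, and its
class $\beta_0\in\Br(U)$ is that of the generic matrices.

We have $\Br(\widetilde U)=0$, so $\Br(U)$ is generated by $\beta_0$ by
\cite[Prop.~6.10]{Sa}. Over any field, $\CH^2(U)\otimes\Q$ is a quotient of
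$\CH^2(B\PGL_r)\otimes\Q$, and the latter does not depend on the field
\cite{EG}. So $\Lambda(C,U)$ is torsion. By Proposition~\ref{P:upper},
$\T(C;\C(U),\beta_0)=0$ for all $C$. But $\T(\Sigma;K,\beta)\ne0$ by
Proposition~\ref{P:vector}.
\end{proof}

All generically free linear actions of $\PGL_r$ are stably birational to the
action on matrices. So part (b) has the following consequence.

\begin{corollary}\label{C:lin}
For these $r$ and $\Sigma$, the action of $\PGL_r$ on the Tyurin data of bundles
with fixed determinant is not stably linearizable.
\end{corollary}

Next we come to the main theorem, in which only function fields are compared.

\begin{theorem}\label{T:main}
Let $\Sigma$ be a very general curve of genus $g\ge2$, and let $\Sigma'$ be any
curve of genus $g$. Suppose that $Y(\Sigma)$ and $Y(\Sigma')$ are stably
birational. Then $J(\Sigma)$ and $J(\Sigma')$ are isogenous. If $g\ge4$, then
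$\Sigma'\cong\Sigma$.
\end{theorem}

\begin{proof}
By Propositions~\ref{P:stable} and~\ref{P:principal}(b) we have
$\T(\Sigma;\C(Y(\Sigma')),0)\ne0$. The Jacobian $J(\Sigma)$ is simple of
dimension $g$. So it has no non-zero homomorphism to a Prym variety of
$\Sigma'$, which has dimension $g-1$. By Proposition~\ref{P:principal}(a) there
is a non-zero homomorphism $J(\Sigma)\to J(\Sigma')$. It is an isogeny. For
$g\ge4$ apply \cite{BP}.
\end{proof}

\begin{remark}
The phase space of the Hitchin system for odd $G$-bundles, with or without a
fixed polar divisor, is birational to a vector bundle over an open subset of
$Y(\Sigma)$. Hence Theorem~\ref{T:main} also holds for these spaces of Lax
operators. Neither the symplectic form nor the Hamiltonians are needed to
recover the curve.
\end{remark}

\section{The case of vector bundles}\label{S:vector}

In this section we prove Proposition~\ref{P:vector}. Put
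$\rho=\rk\Hom(J(C),J(\Sigma))$. This is also the rank of $\Hom(J(\Sigma),J(C))$.

\subsection{The upper bound}

We use the Hecke correspondence \cite{NR1}. Let $W$ be the variety of inclusions
$E'\subset E$, where $E'$ is stable of rank $r$ with determinant $\OO(-P_0)$ and
$E/E'$ has length one at $P_0$. It is a projective bundle over the moduli space
of the $E'$. So $W$ is smooth, projective and rational \cite{KS}, and
$J^3(W)\cong J(\Sigma)$ \cite{NR1}.

Let $W^\circ$ be the open subset where $E$ is stable. If $E$ is stable, every
subsheaf of colength one is stable. Hence $W^\circ\to M$ is the Severi--Brauer
scheme of hyperplanes in $E_{P_0}$, with class $\pm\beta$.

On all of $W$ the bundle $E$ is semistable, and it varies in a versal family. In
such a family the strictly semistable locus has codimension at least
$(r-1)(g-1)\ge2$. By purity $\Br(W^\circ)=\Br(W)=0$. By Amitsur's theorem the
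kernel of $\Br(K)\to\Br(\C(W))$ is generated by $\beta$. So $\Br(M)$ is
generated by $\beta$.

Proposition~\ref{P:upper} now shows that $\T(C;K,\beta)$ embeds into
$\Lambda\otimes\Q/\Z$, where $\Lambda=\Lambda(C,M)$. By Lemma~\ref{L:rank} the
group $\Lambda'=\Lambda/\text{torsion}$ has rank at most $\rho$. Thus
\[
\dim\T(C;K,\beta)[p]\le\dim\Lambda'/p\Lambda'\le\rho .
\]

\subsection{The lower bound}\label{S:lower}

It suffices to show that the map \eqref{E:map} is injective. For this we
specialize $\tau$ to twisted forms of the bundles $\xi^{\oplus r}$, where $\xi$
is an $r$-torsion line bundle.

Let $F=\C(a,b)$ and let $A$ be the symbol algebra $(a,b)$ of degree $r$. Let
$\mathcal B$ be the stack over $F$ of $\SL_1(A)$-torsors on $\Sigma_F$. Such a
torsor is a locally free right $A\otimes\OO$-module $\mathcal F$ of rank one
with a determinant map as in \eqref{E:det}. Over $\overline F$ the stack
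$\mathcal B$ becomes that of $\SL_r$-bundles. So it is smooth and geometrically
irreducible.

Fix $\xi\in\HH^1(\Sigma,\Z/r)$, and view it as a line bundle with trivialized
$r$-th power. The module $\xi\otimes A$ is an $F$-point of $\mathcal B$. It has
a generic generator whose determinant represents $\xi$ in
$\HH^1(\C(\Sigma),\Z/r)$. By \cite[Thm.~6.3]{LMB} this point lifts to an
$F$-point $x$ of a connected affine scheme $S$ which is smooth over
$\mathcal B$. Let $\mathcal F$ be the module on $\Sigma\times S$, and put
$L=F(S)$.

The generic member of $\mathcal F$ is geometrically stable and maps to the
generic point of $M$. So $K\subset L$. We have
\[
D_L=\End_A(\mathcal F_{P_0}),\qquad
\E_L=\mathcal{H}om_A(\mathcal F_{P_0},\mathcal F).
\]
Let $s_0$ generate $\mathcal F_{P_0}$ near $x$, and let $s$ generate
$\mathcal F$ near the generic point of $\Sigma\times\{x\}$. We choose them to
restrict at $x$ to generators of $\xi_{P_0}$ and of the generic fibre of $\xi$,
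both defined over $\C$. Then $s_0$ identifies $D_L$ with $A_L$, and
\[
\beta_L=[A],\qquad \tau_L=[A]\cup(\det s/\det s_0).
\]
In particular $\beta$ has order $r$. Specializing at $x$ as in \eqref{E:sp}, we
obtain $\spe\tau_L=\xi\cup[A]$.

Now assume $\varphi_*\tau=e\cup\beta$ for some $e\in\HH^1(C,\Z)$. Specialization
gives
\[
\varphi(\xi)\cup[A]=e\cup[A]\qquad\text{in }\HH^3(F(C)).
\]
Take the residues along $a=0$ and then along $b=0$. This yields
$\varphi(\xi)=e$ in $\HH^1(C,\Z/r)$, for every $\xi$. The case $\xi=0$ shows
that $e$ is divisible by $r$. Hence $\varphi$ is zero modulo $r$, which means
that it is divisible by $r$ in $\Hom(J(\Sigma),J(C))$.

So $\T(C;K,\beta)$ contains $(\Z/r)^\rho$. This completes the proof of
Proposition~\ref{P:vector}.

\section{The case of principal bundles}\label{S:principal}

In this section we prove Proposition~\ref{P:principal}.

\subsection{Vanishing}

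Assume the hypothesis of part (a). Put $W=N^V$. Let $W^\circ$ be the locus where
$\A$ acts freely, and $U=W^\circ/\A$. The variety $W$ is rational and
$J^3(W)=J(\Sigma)^V$. By Lemma~\ref{L:rank} the group $\Lambda(C,U)$ is torsion.
By Proposition~\ref{P:upper} every $\theta\in\T(C;K,0)$ can be written as
\[
\theta=\sum_je_j\cup b_j,\qquad b_j\in\Br(U).
\]

The complement of $W^\circ$ has codimension at least $2g-2\ge2$. So the units of
$W^\circ$ are constant, its Brauer group is zero, and its Picard group is $\Z^V$
with trivial action of $\A$. By the Hochschild--Serre spectral sequence,
$\HH^2(\A,\C^*)$ maps onto $\Br(U)$. Hence $b_j$ is a sum of cup products of
characters of $\A$. It is represented by an alternating form
$\lambda_j\in\Lambda^2\A^*$, where $\A^*=\Hom(\A,\Z/2)$.

Let $0\ne\xi\in\A$. Its fixed locus in $W$ is a product of Prym varieties and of
copies of $N$. In particular it is connected and stable under $\A$. Blow it up,
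and let $\Delta$ be the exceptional divisor. The decomposition group of $\Delta$
is $\A$. The inertia group is cyclic and contains $\xi$, so it is
$\langle\xi\rangle$. Let $\nu$ be the induced valuation of $K$. Its residue
field is $\kappa=\C(\Delta)^{\A}$, and $\C(\Delta)/\kappa$ has Galois group
$\A/\langle\xi\rangle$. The formula for the residue of a symbol gives
\[
\partial_\nu b_j=\chi_j:=\lambda_j(\xi,\cdot\,)\in(\A/\langle\xi\rangle)^*
\subset\HH^1(\kappa,\Z/2).
\]

Since $\partial_\nu\theta=0$, the class
$\sum e_j\cup\chi_j\in\HH^2(C_\kappa,\Z/2)$ has image zero in $\Br(C_\kappa)$.
So it comes from $\Pic(C_\kappa)$. The Albanese variety of $\Delta$ is a product
of Prym varieties of $\Sigma$. By hypothesis every rational map from $\Delta$ to
$J(C)$ is constant. Hence $\Pic(C_\kappa)=\Pic(C)$, and our class is a multiple
of $[c_0]$. The K\"unneth formula shows that all $\chi_j$ are zero.

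This holds for every $\xi$. Thus $\lambda_j=0$ for all $j$, and $\theta=0$. This
proves (a).

\subsection{Reduction to a single bundle}

For (b) it is enough, by Proposition~\ref{P:omega}, to show that $\omega$ is not
constant.

Let $P$ be an odd $G$-bundle on $\Sigma_L$, for some field $L\supset\C$. The
Brauer classes of the $P_v$ are affine in $v$, so their sum is zero. Formula
\eqref{E:omega}, applied to the quaternion algebras of the $P_v$ over
$L(\Sigma)$, defines a class $\omega(P)\in\HH^3(L(\Sigma))$.

\begin{lemma}\label{L:one}
If $\omega(P)$ is not constant for some $L$ and $P$, then $\omega$ is not
constant.
\end{lemma}

\begin{proof}
By \cite[Thm.~6.3]{LMB} the bundle $P$ comes from an $L$-point of a connected
affine scheme $S$ which is smooth over the stack of odd $G$-bundles. This stack
is irreducible. So the generic bundle $P'$ of $S$ maps to the generic point of
$Y(\Sigma)$. Its quaternion algebras are obtained from the $Q_v$ by extension of
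scalars, and $\omega(P')$ is the image of $\omega$.

Let $x\in S$ be the image of the $L$-point. The norm forms are non-degenerate
over the local ring at the generic point of $\Sigma\times\{x\}$. Hence
\eqref{E:sp} carries $\omega(P')$ to $\omega(P_x)$. If $\omega$ were constant,
then $\omega(P_x)$ and $\omega(P)$ would be constant too.
\end{proof}

We construct such a bundle first on a nodal curve and then deform it.

\subsection{A field and two curves}

Let $y_1,y_2,x_1,\dots,x_m$ be indeterminates over $\Qb$. Put $B=(y_1,y_2)$ and
$x_v=\prod_ix_i^{v_i}$ for $v\in V$.

\begin{lemma}\label{L:field}
There is an extension $F_0$ of $\Qb(y_1,y_2,x_1,\dots,x_m)$ over which $B$ is
not split, and $B\cong(x_v,b_v)$ with some $b_v\in F_0^*$ for every $v\ne0$.
\end{lemma}

\begin{proof}
Pass successively to the function fields of the quadrics
$\langle y_1,y_2,y_1y_2,x_v\rangle$ for $v\ne0$. These extensions are regular,
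so no $x_v$ with $v\ne0$ becomes a square. Suppose that $B$ split at some step.
By the subform theorem \cite[Ch.~X]{Lam}, the form used in this step would be
similar to the norm form of $B$. This is impossible, as its discriminant is
$x_v$. Over the final field the anisotropic form $\langle y_1,y_2,y_1y_2\rangle$
represents $x_v$. So $B$ contains a square root of $x_v$.
\end{proof}

Let $k$ and $F$ be the fields of Puiseux series in $\lambda$ over $\Qb$ and over
$F_0$. Then $k$ is algebraically closed and contained in $F$. Choose a separable
polynomial $h\in\Qb[z]$ of degree $2g-3$ with $h(0)\ne0$. The curve
\[
\Sigma_1:\quad y^2=z(z-\lambda)h(z)
\]
over $k$ has genus $g-1$. The function $z$ has even order everywhere. It defines
a class $\eta\in\HH^1(\Sigma_1,\Z/2)$.

\begin{lemma}\label{L:nonconst}
The class $\eta\cup[B]\in\HH^3(F(\Sigma_1))$ is not constant.
\end{lemma}

\begin{proof}
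It vanishes at the $k$-points of $\Sigma_1$, so it suffices to show that it is
non-zero. The element $z^2h(z)(1-\lambda/z)$ is a square in
$F_0((z))((\lambda))$. Hence $F(\Sigma_1)$ embeds into
$\bigcup_nF_0((z))((\lambda^{1/n}))$. For each $n$, specialization in
$\lambda^{1/n}$ followed by the residue in $z$ carries $(z)\cup[B]$ to
$[B]\ne0$.
\end{proof}

Let $\Sigma_2$ be an elliptic curve over $k$, with a basis
$\varepsilon_1,\varepsilon_2$ of $\HH^1(\Sigma_2,\Z/2)$. Glue $\Sigma_1$ and
$\Sigma_2$ at $k$-points. The result is a stable curve $X_0$ of genus $g$.

\subsection{A bundle on the nodal curve}

Two classes $u,u'\in\HH^1(S,\Z/2)$ on a $k$-scheme $S$ define a torsor under the
Klein four-subgroup of $\PGL_2$. Let $P(u,u')$ be the induced $\PGL_2$-bundle.
Its quaternion algebra is $(u,u')$. The preimage of the Klein group in $\SL_2$
is the quaternion group, so that
\[
w_2(P(u,u'))=u^2+uu'+u'^2 .
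\]
Squares vanish in the cohomology of $F$, because $-1$ is a square. Also
$\eta^2=0$, because $\eta$ lifts to $\HH^1(\Sigma_1,\Z/4)$.

On $\Sigma_{2,F}$ we put, for all $v$,
\[
P_v=P\bigl((y_1)+\varepsilon_1,\ (y_2)+\varepsilon_2\bigr).
\]
This bundle has odd degree, since $\varepsilon_1\varepsilon_2\ne0$. On
$\Sigma_{1,F}$ we put
\[
P_v=P\bigl((y_1),(y_2)\bigr)\ \text{ for } v=0,\qquad
P_v=P\bigl((x_v),\ (b_v)+\eta\bigr)\ \text{ for } v\ne0 .
\]
These bundles have even degree, and by Lemma~\ref{L:field}
\begin{equation}\label{E:w2}
w_2(P_v)=[B]+(x_v)\cup\eta\qquad\text{for all } v\in V.
\end{equation}

The classes $\eta,\varepsilon_1,\varepsilon_2$ vanish at $k$-points. So on both
curves the fibre of $P_v$ at the node is the torsor of $B$. We glue and obtain
bundles $P_v$ on $X_{0,F}$ of odd total degree.

The map $v\mapsto w_2(P_v)$ is constant on $\Sigma_2$. By \eqref{E:w2} it is
affine on $\Sigma_1$. The group $\HH^1(\Sigma_{2,F},\Z/2)$ surjects onto
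$\HH^1(F,\Z/2)$, the corresponding group of the node. By Mayer--Vietoris,
$\HH^2(X_{0,F},\Z/2)$ injects into the sum of the groups of the two components.
Hence $v\mapsto w_2(P_v)$ is affine on $X_{0,F}$.

We compute the sum of the norm forms over $F(\Sigma_1)$. Let $n_B$ be the norm
form of $B$, so $n_0=n_B$. For $v\ne0$ we use
$\pf{b_vz}=\pf{b_v}+\langle b_v\rangle\pf z$ and \eqref{E:witt}, and get
\[
n_v=\pf{x_v,b_vz}=n_B+\pf z\bigl(\pf{x_v}+n_B\bigr).
\]
The number of $v\ne0$ is odd, and $\sum_v\pf{x_v}=\pf{x_1,\dots,x_m}$. Therefore
\begin{equation}\label{E:value}
\sum_vn_v=\pf z\bigl(\pf{x_1,\dots,x_m}+n_B\bigr),\qquad
e_3\Bigl(\sum_vn_v\Bigr)=\eta\cup[B].
\end{equation}

\subsection{Deformation}

Choose \'etale coordinates on the stack of stable curves over $k$, centred at
$X_0$. Substitute for them power series in $s\,k[[s]]$ which are algebraically
independent over $k$. This gives a stable curve $\mathcal X$ over $k[[s]]$ with
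special fibre $X_0$. Its generic fibre is smooth and maps to the generic point
of $\mathcal M_g$.

Bundles on a curve have unobstructed deformations. By Grothendieck's existence
theorem the $P_v$ extend to $\PGL_2$-bundles on $\mathcal X_{F[[s]]}$. By proper
base change
\[
\HH^2(\mathcal X_{F[[s]]},\Z/2)=\HH^2(X_{0,F},\Z/2).
\]
So $v\mapsto w_2(P_v)$ is still affine, and the family comes from a $G$-bundle
$P$. The total degree modulo two is constant in the family. Hence $P$ is odd on
the generic fibre.

Let $\widetilde k\subset\widetilde F$ be the fields of Puiseux series in $s$
over $k$ and over $F$. Suppose that $\omega(P)$ were constant over
$\widetilde F$. Then it would be constant over $F((s^{1/n}))$ for some $n$. The
local ring of $\mathcal X_{F[[s^{1/n}]]}$ at the generic point of
$\Sigma_{1,F}$ is a discrete valuation ring with uniformizer $s^{1/n}$, and the
norm forms are non-degenerate over it. By \eqref{E:value}, specialization
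carries $\omega(P)$ to $\eta\cup[B]$. It carries constant classes to constant
classes. This contradicts Lemma~\ref{L:nonconst}.

Finally, let $\Sigma$ be a complex curve whose moduli point lies on no proper
closed subvariety of $\mathcal M_g$ defined over $\Qb$. Both $\Sigma$ and
$\mathcal X_{\widetilde k}$ are obtained from the geometric generic curve over
$\Qb$ by extension of scalars. The fields $\C$ and $\widetilde k$ are
algebraically closed of the cardinality of the continuum. So there is an
isomorphism $\widetilde k\cong\C$ which carries $\mathcal X_{\widetilde k}$ to
$\Sigma$. It turns $P$ into an odd $G$-bundle on $\Sigma_{\widetilde F}$ for
which $\omega(P)$ is not constant. Lemma~\ref{L:one} now completes the proof of
Proposition~\ref{P:principal}.

\appendix
\section{Example: the class $\tau$ in Tyurin parameters}\label{S:example}

As an illustration we express the objects of Section~\ref{S:vb} through Tyurin
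data. Let $\Delta$ be an effective divisor of degree $g$ with $h^0(\Delta)=1$,
not containing $P_0$. For the trivial bundle $E$ of rank $r$, evaluation
\[
\HH^0(\Sigma,E(\Delta))\to E_{P_0}
\]
is an isomorphism and $\HH^1(\Sigma,E(\Delta))=0$. Hence the same is true for a
general $E\in M$. The inverse of the evaluation is a map
$s:E_{P_0}\otimes\OO\to E(\Delta)$ with $s(P_0)=\mathrm{id}$.

The points where $s$ degenerates are the Tyurin points
$\gamma_1,\dots,\gamma_{rg}$ of $E(\Delta)$. The kernels of $s$ at these points
are the lines $\alpha_i\in\PP(E_{P_0})$. A projective frame of $E_{P_0}$ turns
them into points of $\PP^{r-1}$. So the Tyurin data with
$\sum\gamma_i\in|r\Delta|$ form, birationally, the $\PGL_r$-torsor of projective
frames of $E_{P_0}$. The covariant matrix functions on this torsor are the
elements of $D$. The Lax operators for these data are meromorphic endomorphisms
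of $E$, and their values at $P_0$ lie in $\End(E_{P_0})$.

With this choice of $s$, formula \eqref{E:tau} reads
\[
\tau=\beta\cup(f),\qquad
\operatorname{div}f=\sum_{i=1}^{rg}\gamma_i-r\Delta,\qquad f(P_0)=1 .
\]
The residue of $\tau$ at $\gamma_i$ is the restriction of $\beta$ to the field
of definition of $\gamma_i$. It vanishes because $\alpha_i$ is a point of the
Severi--Brauer variety of $D$ over this field.

\end{document}
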